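\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{Improbability of singularities with parallel four-particle subsystems and with a five-particle subsystem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A singular orbit of the $n$-body problem splits into final subsystems, each of which stays bounded or becomes unbounded. Quaschner proved that the singular orbits whose unbounded subsystems have four particles form a null set, provided that no two of these subsystems have parallel asymptotic directions. For pair potentials of degree $-\alpha$ on $\R^d$ with $\alpha\le 2d/(d+3)$, a range that contains the Newtonian problem in three-dimensional space, we improve this theorem in three ways:
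\begin{itemize}
\item The condition on the directions of the four-particle subsystems is removed.
\item For $d\ge3$ there may also be one unbounded subsystem with five particles. Only this subsystem has to satisfy a direction condition.
\item The interaction constants are arbitrary real numbers, so Coulomb systems are included.
\end{itemize}
The number of particles and the number of subsystems are arbitrary.
\end{abstract}

\section{Introduction}

A solution of the $n$-body problem can end after finite time, either in a collision or because particles escape to infinity. The first problem in Simon's list \cite{Si} asks whether this happens only for a null set of initial conditions. We consider the Hamiltonian
\begin{equation}\label{eq:H}
H(q,p)=\sum_{i=1}^n\frac{|p_i|^2}{2m_i}+\sum_{i<j}\frac{Z_{ij}}{|q_i-q_j|^{\alpha}},
\qquad m_i>0,\quad Z_{ij}\in\R,\quad 0<\alpha<2,
\end{equation}
on the phase space $P=\{(q,p)\in\R^{nd}\times\R^{nd}: q_i\ne q_j \text{ for } i\neq j\}$, where $d\ge2$. Its flow is denoted by $\Phi_t$ and its forward escape time by $T^+$. A point with $T^+<\infty$ is a \textbf{singularity}. A subset of $P$ is \textbf{improbable} if it is contained in a set of Lebesgue measure zero.

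\begin{definition}[Subsystems and escape directions]
For a singular orbit, join $i$ and $j$ if $\liminf_{t\uparrow T^+}|q_i-q_j|=0$. The connected components of this graph are the \textbf{subsystems} of the orbit. A subsystem is \textbf{bounded} if its diameter stays bounded, and \textbf{unbounded} otherwise. An \textbf{escape direction} of a subsystem $U$ is a limit of $q_i(t_k)/|q_i(t_k)|$, where $i\in U$, $t_k\uparrow T^+$ and $|q_i(t_k)|\to\infty$.
\end{definition}

The subsystems are the blocks of Quaschner's final cluster decomposition, in the equivalent form given in \cite{DQ}. An unbounded subsystem has at least four particles. If it has exactly four, then its escape directions are a pair $\pm e$, and $e$ is its asymptotic direction up to sign.

Unbounded singular orbits were constructed by Xia \cite{Xia} for five bodies, and by Xue \cite{Xue} and Gerver, Huang and Xue \cite{GHX} for four. Saari showed that collisions are improbable \cite{Sa1} and that all singularities of the four-body problem are improbable \cite{Sa2}. Extensions to other potentials are due to Fleischer and Knauf \cite{FK1} and Knauf \cite{K}. Duignan and Quaschner \cite{DQ} analysed colliding subsystems under bounded external forces.

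The closest earlier result is Theorem~1 of Quaschner \cite{Q}. It states, for $Z_{ij}=-m_im_j$ and all $n$, that the singularities whose unbounded subsystems have four particles and pairwise non-parallel asymptotic directions are improbable. Our main result is the following.

\begin{theorem}[Improbability without a condition on the four-particle subsystems]\label{thm}
Consider \eqref{eq:H} with arbitrary $n$, arbitrary positive masses and arbitrary real $Z_{ij}$. Assume that $d\ge2$ and
\[
0<\alpha\le\frac{2d}{d+3}.
\]
\begin{enumerate}[(a)]
\item The set of singularities all of whose unbounded subsystems have four particles is improbable.
\item Let $d\ge3$. The set of singularities with the following properties is improbable: one unbounded subsystem has five particles, all other unbounded subsystems have four, and the five-particle subsystem shares no escape direction with any of them.
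\end{enumerate}
In both parts there may be any number of bounded subsystems, of any size.
\end{theorem}

The theorem applies to $\alpha=1$ in every dimension $d\ge3$. The direction condition in (b) is empty if only one subsystem is unbounded. Thus, for $d\geq3$ and $n\le8$, almost every singular orbit has an unbounded subsystem with at least six particles. For $n=5$ this covers all singularities.

We do not solve Simon's problem. Unbounded subsystems with six or more particles, several five-particle subsystems, and the case excluded in (b) remain untreated. We also do not improve on \cite{Q} for $\alpha>2d/(d+3)$, which includes the planar Newtonian problem.

The difficulty with parallel subsystems is that their particles can travel side by side. The small bounds for the integrated forces in \cite{Q} are then unavailable, and the subsystems may exchange unbounded amounts of energy and angular momentum. We show that bounded forces alone keep a four-particle subsystem within bounded distance of an axis, in velocity as well as in position. Subsystems with the same axis are then estimated together. Their total angular momentum is bounded, and this compensates for the freedom in choosing the common axis.

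Section~\ref{sec:prelim} contains the coordinates, a criterion for improbability and the classical dichotomy for subsystems. Section~\ref{sec:coll} treats colliding subsystems, and Section~\ref{sec:unb} describes the motion of unbounded ones. In Section~\ref{sec:vol} we estimate the volumes and prove the theorem. As in \cite{DQ,Q}, one subsystem provides the smallness, while all others are confined to sets of finite volume.

\paragraph{Some notation}
Throughout we assume the hypotheses of the theorem and put
\begin{equation}\label{eq:exp}
\sigma=2/\alpha,\qquad \gamma=\min\{1,3/d\},\qquad\text{so that}\qquad \sigma\ge1+3/d\ge1+\gamma .
\end{equation}
Along a fixed singular orbit we write $T=T^+$. A statement holds at \emph{late} times if it holds on some interval $[T-\delta,T)$ with $0<\delta<1$. The constants in $O(\cdot)$, $\lesssim$ and $\asymp$ may depend on the orbit, but not on time. In volume estimates they depend only on the parameters of \eqref{eq:H} and on an integer $N$, which will be a common bound for the constants of the orbit. We often use that a vector with bounded acceleration on an interval of length $\tau$ has constant velocity up to $O(\tau)$ and is affine up to $O(\tau^2)$. Lebesgue measure is denoted by $\lambda$.

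\section{Preliminaries}\label{sec:prelim}

\subsection{Coordinates for a subsystem}

Particles of different subsystems keep a positive distance on $[0,T)$, so the forces and potentials between them are bounded. Hence the centre of mass $q_C$ of a subsystem $C$ has bounded position, velocity and acceleration. For $i\in C$ put $x_i=q_i-q_C$. These vectors obey the equations of the $|C|$-body problem with bounded additional forces. For $D\subseteq C$, let $m_D$ be the total mass of $D$ and $x_D$ its centre of mass in these coordinates. If $|C|\ge2$, define
\begin{gather*}
R^2=\sum_{i\in C}m_i|x_i|^2,\qquad v^2=\sum_{i\in C}m_i|\dot x_i|^2,\qquad L=\sum_{i\in C}m_i\,x_i\wedge\dot x_i,\\
h=\frac{v^2}2+\sum_{\substack{i,j\in C\\ i<j}}\frac{Z_{ij}}{|x_i-x_j|^\alpha},\qquad
\rho=\min_{\substack{i,j\in C\\ i\ne j}}|x_i-x_j|,\qquad A(t)=\int_0^tv^2 .
\end{gather*}
We add the index $C$ when necessary.

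At a given time, the \textbf{bodies} of $C$ are a closest pair and the remaining single particles. The position of a body is its centre of mass. On an interval where the closest pair is unique at each time, the bodies do not change. If moreover their mutual distances are at least $1/2$ and $\rho$ is small, they have bounded accelerations.

\textbf{Jacobi coordinates} arise by merging two blocks $D,D'$ at a time, starting from single particles. Each merger gives the vectors
\[
\xi=\Bigl(\frac{m_Dm_{D'}}{m_D+m_{D'}}\Bigr)^{1/2}(x_D-x_{D'}),\qquad \eta=\dot\xi .
\]
We number them $(\xi_0,\eta_0),\dots,(\xi_{|C|-2},\eta_{|C|-2})$. Along an orbit, the first merger is always that of a closest pair. We have
\[
R^2=\sum|\xi_j|^2,\qquad v^2=\sum|\eta_j|^2,\qquad R\dot R=\sum\ip{\xi_j}{\eta_j},\qquad L=\sum\xi_j\wedge\eta_j .
\]
The Jacobi coordinates of all subsystems, together with all $(q_C,\dot q_C)$, are linear coordinates on $P$. Only finitely many such coordinate systems exist.

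\subsection{A criterion for improbability}

In place of the Poincar\'e surfaces of \cite{FK2} we use an integrated form of the same idea.

\begin{lemma}[Time integrals along singular orbits]\label{lem:crit}
Let $g_j\ge0$, $j\in\N$, be Borel functions on $P$, and let $N\in\N$. Then
\[
\lambda\Bigl\{T^+\le N,\ \ \liminf_{j\to\infty}\int_0^{T^+}g_j\circ\Phi_t\,dt\ge\frac1N\Bigr\}\le N^2\sup_j\int_Pg_j\,d\lambda .
\]
In particular, if $g\ge0$ is integrable, the singularities with $\int_0^{T^+}g\circ\Phi_t\,dt=\infty$ are improbable.
\end{lemma}

\begin{proof}
The map $\Phi_t$ is injective and volume preserving on the open set $\{T^+>t\}$. By Tonelli's theorem,
\[
\int_P\int_0^{\min\{N,T^+\}}g_j\circ\Phi_t\,dt\,d\lambda\le N\int_Pg_j\,d\lambda .
\]
Now apply Fatou's lemma and Markov's inequality. For the last assertion take $g_j=\eps g$ and let $\eps\to0$.
\end{proof}

Our volume estimates rest on the volumes of a spherical shell and of a cylinder. For $b,\Delta>0$, $E\in\R$, $\xi\in\R^d\setminus\{0\}$ and any bivector $\beta$,
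\begin{align}
\lambda\{\eta\in\R^d:|\eta|\le b,\ \bigl||\eta|^2-E\bigr|\le\Delta\}&\lesssim b^{d-2}\Delta,\label{eq:shell}\\
\lambda\{\eta\in\R^d:|\eta|\le b,\ |\xi\wedge\eta-\beta|\le\Delta\}&\lesssim b\,(\Delta/|\xi|)^{d-1}.\label{eq:cyl}
\end{align}

\subsection{The theorems of Painlev\'e and von Zeipel for subsystems}

The next lemma is a quantitative form of results in \cite[Section 3]{DQ}. The argument for $R\to\infty$ is von Zeipel's, see \cite{M}. We include the proof for completeness.

\begin{lemma}[Dichotomy]\label{lem:dich}
Let $C$ be a subsystem with $|C|\ge2$.
\begin{enumerate}[(i)]
\item If $A$ is bounded, then $h$ is bounded and $R\to0$.
\item If $A$ is unbounded, then $R\to\infty$, $R\dot R=(1-\alpha/2+o(1))A$ and $R+|h|=o(\dot R)$. In particular, $1\le R\le v$ and $|h|\le v$ at late times, and $v\to\infty$.
\end{enumerate}
In both cases $v\lesssim\rho^{-\alpha/2}$ at late times. Hence $\rho\to0$ and $\rho v\to0$.
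\end{lemma}

\begin{proof}
We have $|\dot R|\le v$ and $|\dot h|\lesssim v$, so
\[
R+|h|\lesssim1+\int_0^tv\lesssim1+\sqrt A .
\]
The Lagrange--Jacobi identity reads $\frac d{dt}(R\dot R)=(1-\alpha/2)v^2+\alpha h+O(R)$. Therefore
\[
R\dot R=(1-\alpha/2)A+O(1+\sqrt A).
\]
If $A$ is bounded, then $h$ is bounded and all $x_i$ converge. Their limits agree, by the definition of a subsystem. This proves (i).

Let $A\to\infty$. For fixed $s<t$ we have $\int_s^tv\le((T-s)A(t))^{1/2}$, so $\int_0^tv=o(\sqrt A)$. Thus $R+|h|=o((R\dot R)^{1/2})$, which gives $R+|h|=o(\dot R)$.

Now $R$ is increasing at late times. Suppose its limit is finite. Among the accumulation points of $(x_i(t))_{i\in C}$ as $t\uparrow T$, choose one with the fewest distinct positions. Its coincidences define a partition of $C$ into at least two blocks $D$. Write $R^2=E+I$ with $E=\sum_Dm_D|x_D|^2$. By minimality and compactness there is an $\eps>0$ such that different blocks are at least $\eps$ apart at all late times with $I\le\eps$. At these times $\ddot E\ge-O(1)$.

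We have $\liminf I=0$. Since $C$ is a subsystem, also $I>\eps$ at arbitrarily late times. Hence there are arbitrarily late intervals on which $I\le\eps$, with equality at both ends and $I\le\eps/2$ at some interior point. At that point $E$ exceeds both of its end values by $\eps/2-o(1)$. This contradicts $\ddot E\ge-O(1)$, because the lengths of the intervals tend to zero.

Finally, $v^2\le2|h|+O(\rho^{-\alpha})$ yields the last assertions in both cases.
\end{proof}

\section{Analysis of a colliding subsystem}\label{sec:coll}

For attractive forces, sets of finite volume that contain a colliding subsystem were found in \cite{DQ}. To allow all signs, we use only that the kinetic energy is integrable in time, a fact that is also central in \cite{FK1}.

\begin{proposition}[Sets for a colliding subsystem]\label{prop:coll}
For each index set $C$ with $|C|\ge2$ there are increasing Borel sets $\mathcal B_N$, $N\in\N$, in the space of the variables $(x_i,\dot x_i)_{i\in C}$ with the following properties. On $\mathcal B_N$ we have $\rho\le1$, and $\int_{\mathcal B_N}\rho^{-1-\alpha/2}\,d\lambda<\infty$. If $C$ is a bounded subsystem of an orbit, then for some $N$ it lies in $\mathcal B_N$ at all late times, and $\int_0^T\rho^{-1-\alpha/2}\,dt=\infty$.
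\end{proposition}

\begin{proof}
Let $C$ be bounded. Then $A$ is bounded, so $|x_i(t)-x_i(s)|\lesssim|t-s|^{1/2}$. Let $\emptyset\ne D\subsetneq C$, and let $r$ be the smallest distance between $D$ and $C\setminus D$ at a late time $t$. For a small constant $c$ and $\tau=cr^2$, this distance is at least $r/2$ on $[t-\tau,t]$. There $|\ddot x_D|\lesssim r^{-1-\alpha}$, and hence
\begin{equation}\label{eq:gap}
|\dot x_D(t)|\lesssim\tau^{-1/2}+\tau r^{-1-\alpha}\lesssim1/r .
\end{equation}

Take a spanning tree on $C$. For an edge $e=\{i,j\}$ with $i<j$, let $y_e=x_i-x_j$ and $\pi_e=m_D\dot x_D$, where $D$ is the component of $i$ after deleting $e$. The $(y_e,\pi_e)$ are linear coordinates. Let $\mathcal B_N$ consist of the states with $|h|\le N$ and $v\le N\rho^{-\alpha/2}$ for which some tree has an edge $e_0$ with $|y_{e_0}|=\rho$ and satisfies
\[
|y_e|\le1,\qquad|\pi_e|\le N/|y_e|\qquad\text{for all edges }e .
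\]
In a spanning tree of minimal total length, each edge realises the smallest distance between the two components that it joins. So \eqref{eq:gap} and Lemma~\ref{lem:dich} show that $C$ lies in some $\mathcal B_N$ at late times.

Fix the tree and $e_0$. Completing the square in the kinetic energy and using \eqref{eq:shell}, we see that integration over $\pi_{e_0}$ gives $O(\rho^{-\alpha(d-2)/2})$. Every other edge contributes at most a constant times $\int_{\rho\le|y|\le1}|y|^{-d}dy\lesssim|\log\rho|$. Consequently
\[
\int_{\mathcal B_N}\rho^{-1-\alpha/2}\,d\lambda\lesssim\int_0^1\rho^{(d-1)(1-\alpha/2)-1}|\log\rho|^{|C|-2}\,d\rho<\infty .
\]
Along the orbit, $|\dot\rho|/\rho\lesssim\rho^{-1-\alpha/2}$ almost everywhere and $\rho\to0$. So the time integral diverges.
\end{proof}

\section{Analysis of unbounded subsystems}\label{sec:unb}

In this section $U$ is an unbounded subsystem and all times are late. By Lemma~\ref{lem:dich}, $R$ is increasing and $\rho\lesssim v^{-\sigma}$.

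\subsection{Encounters with large angular momentum}

\begin{lemma}[Small deflection]\label{lem:fly}
For each $\eps\in(0,1/2]$, every sufficiently large $M$ has the following property. Let $B,B'$ be two bodies at a time $t_*$ in a late interval $I$. Put $G=B\cup B'$ and $z=x_B-x_{B'}$. Suppose that on $I$ the particles of $G$ have distance at least $1$ from those of $U\setminus G$. If $|G|=3$, suppose also that on $I$ every closest pair lies in $G$. If
\[
|z(t_*)|\le2,\qquad u:=|\dot z(t_*)|\ge M,\qquad\ell:=|z\wedge\dot z|(t_*)\ge Mu^{-\gamma},
\]
then throughout $I$ the sets $B,B'$ are bodies and
\[
|\dot z-\dot z(t_*)|\le\eps u,\qquad|z|\ge Mu^{-\sigma}/4,\qquad|z|\ge10\rho .
\]
\end{lemma}

\begin{proof}
Put $b=\ell/(4u)$. By \eqref{eq:exp}, $Mu^{-\sigma}/4\le b\le1/2$. Consider the maximal subinterval around $t_*$ on which $|\dot z-\dot z(t_*)|\le\eps u$ and $|z|\ge b$. There $v\gtrsim u$, so $\rho\lesssim u^{-\sigma}$, and $|z|\ge10\rho$ if $M$ is large. Hence $B,B'$ remain bodies. The forces between their particles are parallel to vectors $z+O(\rho)$, so
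\[
|\ddot z|\lesssim1+|z|^{-1-\alpha},\qquad|z\wedge\ddot z|\lesssim|z|+\rho|z|^{-1-\alpha}.
\]
The component of $z$ along $\dot z(t_*)$ increases with speed at least $u/2$. Therefore
\[
\int|z|^{-1-\alpha}dt\lesssim b^{-\alpha}/u\lesssim M^{-\alpha}u .
\]
It follows that $|\dot z-\dot z(t_*)|\le\eps u/2$ for large $M$.

For $|t-t_*|\le6/u$ we have $|z|\lesssim1$, and $z\wedge\dot z$ changes by $O(u^{-1}+u^{1-\sigma})=O(\ell/M)$. Thus $|z|\ge(3\ell/4)/(2u)>b$ at these times. For $|t-t_*|>6/u$ we have $|z|\ge3-2>b$. Both defining inequalities are therefore strict, and the subinterval is all of $I$.
\end{proof}

\subsection{Subsystems with four particles}

The picture of a messenger travelling between two outer bodies goes back to Saari \cite{Sa2}. For asymptotic directions and for geometric growth, compare \cite{K,Q,Q2}. What matters here is that the following proposition needs nothing about the external forces except boundedness.

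\begin{proposition}[Motion near an axis]\label{prop:axis}
Let $|U|=4$. There is a line $\R e$, the \textbf{axis} of $U$, such that the following holds.
\begin{enumerate}[(i)]
\item All $x_i$ stay within distance $O(1)$ of $\R e$.
\item At each late time there are Jacobi coordinates in which $\xi_2,\eta_2$ are within $O(1)$ of $\R e$, and either $\xi_1,\eta_1$ are within $O(1)$ of $\R e$ or $|\xi_1\wedge\eta_1|\lesssim1$.
\item $\int_0^TR\,(1+|x_i|)^{-2}dt<\infty$ for all $i\in U$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: passages and encounters.} Join two particles if their distance is at most $1$. Since $\rho\to0$ and $R\to\infty$, this graph has two or three components. On a maximal open interval with three components, these components are three fixed bodies with bounded accelerations. Such an interval cannot extend to $T$, since $U$ is a subsystem. At each of its endpoints, two of the bodies have distance $1+o(1)$. If they are the same two at both ends, their distance is at most $1+o(1)$ throughout. Otherwise we call the closed interval a \emph{passage}.

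During a passage some distance changes by more than $1$, so passages do not accumulate before $T$. Outside the passages, $U$ consists of two groups of diameter at most $3$ and mutual distance $\asymp R$, and this splitting is locally constant. As $U$ is a subsystem, there are infinitely many passages $[s_k,t_k]$. We call the intervals $[t_k,s_{k+1}]$ \emph{encounters}. (For $|U|\le3$ the splitting could never change, which is why unbounded subsystems have at least four particles.)

Fix a passage $[s,t]$. Name the bodies so that $B_2$ is close to $B_1$ at time $s$ and close to $B_3$ at time $t$. With $m=m_U$ and $\mu_j=m_{B_j}$, put
\[
X=\Bigl(\frac{m\mu_3}{m-\mu_3}\Bigr)^{1/2}x_{B_3},\quad
Y=-\Bigl(\frac{m\mu_1}{m-\mu_1}\Bigr)^{1/2}x_{B_1},\quad
\kappa=\Bigl(\frac{\mu_1\mu_3}{(m-\mu_1)(m-\mu_3)}\Bigr)^{1/2}<1 .
\]
Up to sign, $X$ is the Jacobi vector between the two groups of the preceding encounter, and $Y$ is that of the following one. Since $\sum\mu_jx_{B_j}=0$, the vectors
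\[
\zeta=X-\kappa Y,\qquad\zeta'=Y-\kappa X
\]
are positive constant multiples of $x_{B_3}-x_{B_2}$ and $x_{B_2}-x_{B_1}$, respectively. Hence $\zeta(t)$ and $\zeta'(s)$ are $O(1)$. The accelerations are bounded, so with $\tau=t-s$ we have on the whole passage
\begin{equation}\label{eq:vel}
\tau\dot\zeta=-(1-\kappa^2)X(s)+O(1),\qquad\tau\dot\zeta'=(1-\kappa^2)Y(t)+O(1).
\end{equation}
Put
\[
r=|Y(t)|\asymp R(t),\qquad\nu=Y(t)/r,\qquad W=r/\tau,\qquad u=|\dot\zeta(t)|\asymp R(s)/\tau .
\]
All bodies have velocities $O(W)$. Moreover, $u\to\infty$ and $W/u=o(r)$ along the sequence of passages.

\emph{Step 2: angular momenta.} At time $s$ we have $0<R\dot R=\ip X{\dot X}+O(W)$. Also $\frac d{dt}\ip X{\dot X}\ge-O(r)$ on the passage, so $\ip X{\dot X}(t)\ge-O(W)$. Since $X(t)=\kappa r\nu+O(1)$, this gives $\ip\nu{\dot X(t)}\ge-o(W)$. Together with \eqref{eq:vel}, we find at time $t$
\begin{equation}\label{eq:out}
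\ip\nu{\dot Y}\gtrsim W,\qquad\ip\nu{\dot x_{B_j}-\dot x_{B_1}}\gtrsim W\quad(j=2,3).
\end{equation}

We claim that $|\zeta\wedge\dot\zeta|(t)\lesssim1$. If this quantity exceeds a suitable constant, Lemma~\ref{lem:fly} applies to $B_2,B_3$ from time $t$ on, as long as their particles have distance at least $1$ from those of $B_1$. During that time the three bodies persist, and their velocities change by $O(\eps u+1)$. For a small fixed $\eps$, the last two inequalities in \eqref{eq:out} persist as well. The quantities $\ip\nu{x_{B_j}-x_{B_1}}$, which are $\gtrsim r$ at time $t$, therefore increase until $T$. So $B_1$ never approaches the other particles again. This contradiction proves the claim.

During the following encounter, $L-Y\wedge\dot Y$ is the sum of the internal angular momenta of the two groups. It is bounded at time $t$, by the claim and $\rho v\to0$. Its derivative is bounded, because the groups have bounded diameters. Also $|\dot L|\lesssim R$, so $|L|\lesssim R$. Thus
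\begin{equation}\label{eq:enc}
|L-Y\wedge\dot Y|\lesssim1,\qquad|Y\wedge\dot Y|\lesssim R\qquad\text{during the encounter.}
\end{equation}
Applied to the preceding encounter, this gives $|X\wedge\dot X|(s)\lesssim r$, and hence $|X\wedge\dot X|(t)\lesssim r$.

\emph{Step 3: alignment at time $t$.} Let $\perp$ denote the component orthogonal to $\nu$. By \eqref{eq:enc}, $|\dot Y^\perp|\lesssim1$. Inserting $X=\kappa Y+\zeta$ into $X\wedge\dot X$, we obtain
\[
r|\dot\zeta^\perp|=|Y\wedge\dot\zeta|\lesssim r+|\zeta\wedge\dot Y|\lesssim r+W|\zeta^\perp| .
\]
By the claim, the bounded vector $\zeta$ is within $O(1/u)$ of the line $\R\dot\zeta$. Hence $|\zeta^\perp|\lesssim(1+|\dot\zeta^\perp|)/u$. Since $W/u=o(r)$, it follows that $|\dot\zeta^\perp|\lesssim1$. We conclude:
\begin{equation}\label{eq:al}
\text{at time $t$, the vectors $X,Y,\dot X,\dot Y$ have length $O(W)$ and are within $O(1)$ of $\R\nu$.}
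\end{equation}

\emph{Step 4: convergence.} Index these objects by the number $k$ of the passage, and put $w_k=|\dot Y_k(t_k)|\asymp W_k$. On $[t_{k-1},t_k]$ the vector $Y_{k-1}=\pm X_k$ has bounded acceleration. By \eqref{eq:out} and \eqref{eq:al}, its velocity there is $w_{k-1}\nu_{k-1}+O(1)$. Hence $Y_{k-1}(s_k)$ has direction $\nu_{k-1}+o(1)$. By \eqref{eq:vel}, the angle between $\dot X_k$ and $-\dot\zeta_k$ tends to zero. The identity $\kappa_k\dot Y_k=\dot X_k-\dot\zeta_k$ now gives
\[
\kappa_kw_k\ge w_{k-1}-O(1).
\]
Since $w_k\to\infty$ and $\kappa_k<1$ takes finitely many values, $\liminf w_k/w_{k-1}>1$.

The vector $\dot X_k(t_k)$ has length $\asymp w_{k-1}$ and is within $O(1)$ of both $\R\nu_{k-1}$ and $\R\nu_k$. So these lines form an angle $O(1/w_{k-1})$. Summing a geometric series shows that they converge to a line $\R e$, whose angle with $\R\nu_k$ is $O(1/w_k)$. Therefore \eqref{eq:al} holds with $\R e$ in place of $\R\nu$.

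By bounded acceleration, $X,Y,\dot X,\dot Y$ are within $O(1)$ of $\R e$ on the whole passage, and so are $Y,\dot Y$ on the following encounter. This proves (i). It also proves (ii) with $\xi_2=\pm Y$, where during an encounter we use \eqref{eq:enc} and $\rho v\to0$.

\emph{Step 5: proof of (iii).} During encounters, $|x_i|\asymp R$. During a passage, $x_i=y+O(1)$ with $y$ affine and $|y(t)|\asymp r$. Either $|y|\ge|y(t)|/2$ throughout, or $|\dot y|\gtrsim r/\tau$. In both cases $\int_s^t(1+|y|)^{-2}\lesssim\tau/r$. Thus each passage contributes $O(\tau)$ to the integral in (iii).
\end{proof}

\subsection{Exchange of angular momentum and energy}

Consider an orbit as in part (a) or (b) of the theorem. A \textbf{family} is a maximal collection of unbounded four-particle subsystems with the same axis. The five-particle subsystem, if present, is a family by itself. By Proposition~\ref{prop:axis}(i) and the hypothesis in (b), different families share no escape direction. Put $\theta=(2-\alpha)/8$.

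\begin{proposition}[Bounds for the exchanged quantities]\label{prop:exch}
For each family $\mathcal K$, the sum $\sum_{U\in\mathcal K}L_U$ is bounded. If $U_1,\dots,U_k$, $k\ge1$, are all the unbounded four-particle subsystems, then at late times
\[
\Bigl|\sum_{l=1}^kh_{U_l}\Bigr|\lesssim\max_lv_{U_l}^{1-\theta/2}.
\]
\end{proposition}

\begin{proof}
If the particle $i$ belongs to a family and $j$ does not belong to that family, then
\begin{equation}\label{eq:sep}
|q_i-q_j|\gtrsim1+|q_i| .
\end{equation}
(This plays the role of the double-cone estimate of \cite{Q}.) Otherwise $|q_i-q_j|=o(1+|q_i|)$ along a sequence of times. Since $|q_i-q_j|$ is bounded below, both particles would go to infinity along this sequence and have a common escape direction, which is impossible.

By \eqref{eq:sep}, the torque about the origin that $j$ exerts on $i$ is bounded. So the total angular momentum of the family is bounded. The centres of mass contribute only $O(1)$ to it, and the first assertion follows.

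The energy of the union $U_1\cup\dots\cup U_k$, including all potentials within this union, equals $\sum_lh_{U_l}+O(1)$. By \eqref{eq:sep}, the modulus of its derivative is
\[
\lesssim\sum_l\sum_{i\in U_l}v_{U_l}(1+|x_i|)^{-1}.
\]
Consider one $U_l$. By Lemma~\ref{lem:dich}, $\theta A\le R\dot R/2$ at late times, and so
\[
\frac d{dt}\bigl(AR^{-\theta}\bigr)=R^{-\theta}\bigl(v^2-\theta A\dot R/R\bigr)\ge\tfrac12v^2R^{-\theta}.
\]
Integrate from a fixed late time. The Cauchy--Schwarz inequality and Proposition~\ref{prop:axis}(iii) give
\[
\Bigl(\int^t\frac v{1+|x_i|}\Bigr)^2\le\int^tv^2R^{-\theta}\int^t\frac{R^\theta}{(1+|x_i|)^2}\lesssim AR^{-\theta}\lesssim R^{1-\theta}v\le v^{2-\theta}.\qedhere
\]
\end{proof}

\subsection{A subsystem with five particles}

We first show that bodies which do not come very close to each other cannot change their velocities much, however many encounters they have.

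\begin{lemma}[Change of velocities]\label{lem:kin}
Let $a,c>0$. Suppose that points $y_1,\dots,y_k$ with masses $\mu_i>0$ satisfy $\mu_i\ddot y_i=\sum_{j\ne i}f_{ij}+F_i$ on $[t_0,t_1]$, where
\[
f_{ij}=-f_{ji},\qquad|f_{ij}|\le c\,(a+|y_i-y_j|)^{-1-\alpha},\qquad\int_{t_0}^{t_1}|F_i|\,dt\le c\,a^{-\alpha/2}.
\]
Then $|\dot y_i-\dot y_i(t_0)|\le Ka^{-\alpha/2}$ on $[t_0,t_1]$, where $K$ depends only on $c$, $\alpha$, $k$ and the masses.
\end{lemma}

\begin{proof}
Put $\omega=a^{-\alpha/2}$ and use induction on $k$. The case $k=1$ is clear. Let $K'$ be a constant that is valid for all proper subsets of the points, with $2c$ in place of $c$. Fix $M>\max\{4K',4k/\alpha\}$.

The velocity of the centre of mass changes by $O(\omega)$. So the assertion holds up to the first time $t'$, if any, at which two velocities differ by at least $kM\omega$. Let $e$ be the direction of this difference. At time $t'$ the points split into two nonempty sets such that $\ip{\dot y_i-\dot y_j}e\ge M\omega$ for all $i$ in the first set and $j$ in the second. As long as these quantities are at least $M\omega/2$, such pairs satisfy
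\[
\int_{t'}^t|f_{ij}|\le\frac{2c}{M\omega}\int_\R(a+|s|)^{-1-\alpha}ds=\frac{4c\omega}{\alpha M}\le\frac{c\omega}k .
\]
The induction hypothesis then applies to both sets, so each velocity changes by at most $K'\omega<M\omega/4$ after $t'$. Hence the lower bound $M\omega/2$ persists up to $t_1$.
\end{proof}

We now define the sets that a five-particle subsystem has to visit. In $S$, two distances are very small and two of the three resulting groups move nearly along a collision line. In $S_u$, a group has just broken up with speed about $u$, and one fragment is aimed at another group.

\begin{definition}[Sets for five particles]\label{def:five}
Let $N,w\in\N$ and $0<\eps<1$. Fix Jacobi coordinates for five particles and a number $\mu\ne0$. For $\omega\ge1$ consider the conditions
\begin{equation}\label{eq:star}
\begin{gathered}
|\xi_0|\le N\omega^{-\sigma},\qquad|\eta_0|\le N|\xi_0|^{-\alpha/2},\qquad|\xi_2\wedge\eta_2+\xi_3\wedge\eta_3|\le N,\\
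|\xi_2|,|\xi_3|\le\eps\omega,\qquad|\eta_2|,|\eta_3|\le N\omega .
\end{gathered}
\end{equation}
The set $S$ is given by \eqref{eq:star} with $\omega=w$ and
\[
|\xi_1|\le Nw^{-\sigma},\qquad|\eta_1|\le Nw,\qquad|\xi_2\wedge\eta_2|\le Nw .
\]
For $u\in\{1,2,4,\dots\}$, the set $S_u$ is given by \eqref{eq:star} with $\omega=\max\{u,w\}$ and
\[
|\xi_1|\le N,\quad u/N\le|\eta_1|\le Nu,\quad|\xi_1\wedge\eta_1|\le Nu^{-\gamma},\quad|\xi_2\wedge(\eta_2+\mu\eta_1)|\le N\omega .
\]
Let $\Gamma_{N,\eps,w}$ be the sum of the functions
\[
w^{-1}|\xi_0|^{-1-\alpha}\,\ind_S+\sum_uu\,\ind_{S_u}
\]
over all Jacobi coordinates and over the finitely many nonzero, mass-dependent values of $\mu$ that occur in the next proof.
\end{definition}

\begin{proposition}[The sets are visited]\label{prop:visit}
Let $|U|=5$ and let $L$ be bounded. Let $t_0=t_0(w)$ be the last time with $v=w$, so that $t_0\to T$ as $w\to\infty$. For every sufficiently large $N$ and every $\eps\in(0,1)$,
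\[
\liminf_{w\to\infty}\int_{t_0}^T\Gamma_{N,\eps,w}\,dt\ge1/N .
\]
\end{proposition}

\begin{proof}
All constants below are independent of $w$ and $\eps$. We begin with an observation. If, at some time after $t_0$ and for some $\omega\ge w$,
\begin{equation}\label{eq:suff}
v\gtrsim\omega,\qquad\text{all bodies have velocities }O(\omega),\qquad|\xi_1\wedge\eta_1|\lesssim1,
\end{equation}
then \eqref{eq:star} holds for large $N$ and $w$. Indeed, $R\dot R\lesssim R\omega+\rho v$, so $R=o(\dot R)=o(\omega)$. The other conditions follow from Lemma~\ref{lem:dich} and the bound on $L$.

After $t_0$ we have $v\ge w$. So we can choose $a\asymp w^{-\sigma}$ with $\rho\le a/10$ on $[t_0,T)$. Let $t_1\ge t_0$ be the first time at which the second smallest of the ten distances is at most $a$. This time exists: otherwise the closest pair would be fixed and all other distances would stay above $a$, although $U$ is a subsystem.

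At time $t_1$ all bodies have velocities $O(w)$. This is clear if $t_1=t_0$. If $t_1>t_0$, the four bodies are fixed on $[t_0,t_1]$ and have mutual distances at least $0.9a$, so Lemma~\ref{lem:kin} applies.

The two shortest distances at time $t_1$ split $U$ into three \emph{groups}, of sizes $3,1,1$ or $2,2,1$ and of diameter at most $2a$. Their centres have velocities $O(w)$. For two of the groups let $y$ be the difference of their centres, and consider the set $y(t_1)+\R\dot y(t_1)$.

\emph{Case 1: for some two groups, this set meets the closed ball of radius $20$ about $0$.} Then $|y\wedge\dot y|(t_1)\lesssim w$. All accelerations are $O(\rho^{-1-\alpha})$ and $v\to\infty$, so $\int_{t_1}^T\rho^{-1-\alpha}=\infty$. For a small constant $\delta>0$, let $I$ be the interval starting at $t_1$ with
\[
\int_I\rho^{-1-\alpha}dt=\delta w .
\]
Its length is $O(\delta a/w)$, and on $I$ every particle changes its velocity by $O(\delta w)$.

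If $t_1=t_0$, all particles have velocities $O(w)$ on $I$ and move by $O(\delta a)$. If $t_1>t_0$, this holds for the bodies of time $t_1$, and for small $\delta$ the closest pair stays the same. In both situations, on $I$ the current bodies have velocities $O(w)$ and the groups have diameter $O(a)$.

Suppose that the groups have mutual distances at least $2$ at time $t_1$. Choose $\xi_0,\xi_1$ inside the groups and $\xi_2$ proportional to $y$. Then $|\xi_1|\lesssim a$, so \eqref{eq:suff} holds with $\omega=w$. Since $y=O(w)$ has bounded acceleration, $|\xi_2\wedge\eta_2|\lesssim w$ throughout $I$.

If instead two groups have distance less than $2$, choose the coordinates at each time by always merging the two nearest blocks. Then $|\xi_1|\lesssim a$ and $|\xi_2|\lesssim1$, and the same conclusions hold.

So the subsystem lies in one of the sets $S$ at each time in $I$, and $\int_I\Gamma_{N,\eps,w}\,dt\gtrsim\delta$.

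\emph{Case 2: all three sets miss this ball.} Let $t_3>t_1$ be the first time at which two particles of different groups have distance $1$. It exists because $U$ is a subsystem. On $[t_1,t_3]$ the centres of the groups have bounded accelerations, velocities $O(w)$ and mutual distances at least $19$. Hence one of the two groups that meet has diameter at least $9$ at time $t_3$. Call it $G$ and call the other one $G'$. Let $t_2<t_3$ be the last time at which $G$ has diameter $1$.

On $[t_1,t_3]$ every closest pair lies inside a group. Hence on $[t_2,t_3]$ the bodies are fixed and have bounded accelerations, $G$ consists of two bodies $B,B'$, and $G'$ is a body. Let $B$ be the body that meets $G'$, and put $z=x_B-x_{B'}$ and $u_*=|\dot z(t_2)|$. From $|z(t_2)|=1+o(1)$ and $|z(t_3)|\ge8$ we get
\[
u_*\ge6/(t_3-t_2)\to\infty\qquad(w\to\infty).
\]

We claim that $|z\wedge\dot z|(t_2)<Mu_*^{-\gamma}$ for a large constant $M$. Otherwise Lemma~\ref{lem:fly} applies on $[t_1,t_2]$, with $t_*=t_2$ and relative error $1/2$. Then $B,B'$ are bodies at time $t_1$, so $u_*/2\le|\dot z(t_1)|\lesssim w$. It follows that
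\[
2a\ge|z(t_1)|\ge Mu_*^{-\sigma}/4\gtrsim Mw^{-\sigma},
\]
which is false for large $M$.

Let $u$ be the power of two with $u\le u_*<2u$, and let $\omega=\max\{u,w\}$. On the interval $I=[t_2,t_2+1/u_*]\subset[t_2,t_3]$ we have
\[
|z|\le3,\qquad|\dot z|\asymp u,\qquad|z\wedge\dot z|\lesssim u^{-\gamma}.
\]
Take $\xi_1$ proportional to $z$ and $\xi_2$ proportional to $y=x_G-x_{G'}$. Then \eqref{eq:suff} holds. The vector
\[
\tilde y=x_B-x_{G'}=y+(m_{B'}/m_G)z
\]
satisfies $\tilde y(t)+(t_3-t)\dot{\tilde y}(t)=O(1)$ for $t\in I$. Since $y=\tilde y+O(1)$, we get $|y\wedge\dot{\tilde y}|\lesssim|\dot{\tilde y}|\lesssim\omega$. Here $\dot{\tilde y}$ is a constant multiple of $\eta_2+\mu\eta_1$, where $\mu\ne0$ is determined by the masses of $B$, $B'$ and $G'$. So the subsystem lies in $S_u$ throughout $I$, and $\int_I\Gamma_{N,\eps,w}\,dt\ge1/2$.
\end{proof}

\section{The volume estimates}\label{sec:vol}

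\begin{definition}[A set for all four-particle subsystems]\label{def:four}
Fix disjoint four-element sets $U_1,\dots,U_k$, $k\ge1$, a grouping of them into families, and $N\in\N$. Let $\mathcal A_N$ consist of the internal states of $U_1,\dots,U_k$ for which Jacobi coordinates can be chosen with the following properties.
\begin{enumerate}[(i)]
\item Each $U_l$ satisfies $1\le R\le v$, $|h|\le v$ and $|\xi_0|\le Nv^{-\sigma}$.
\item $|\sum_lh_{U_l}|\le N\max_lv_{U_l}^{1-\theta/2}$.
\item In each $U_l$, the pair $(\xi_2,\eta_2)$ is \emph{marked}. The pair $(\xi_1,\eta_1)$ is either marked or satisfies $|\xi_1\wedge\eta_1|\le N$.
\item In each family, all vectors of marked pairs are within distance $N$ of a common line through $0$, and the sum of $\xi\wedge\eta$ over the marked pairs has norm at most $N$.
\end{enumerate}
\end{definition}

This is a Borel set, since the space of lines is compact. Consider an orbit as in the theorem whose unbounded four-particle subsystems are $U_1,\dots,U_k$, with the given families. For large $N$ these subsystems lie in $\mathcal A_N$ at all late times. This follows from Lemma~\ref{lem:dich} and Propositions~\ref{prop:axis} and~\ref{prop:exch}, because the unmarked pairs, including $(\xi_0,\eta_0)$, have bounded angular momenta.

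\begin{proposition}[Finite volume for four particles]\label{prop:vol4}
The function $v_{U_1}/R_{U_1}$ is integrable over $\mathcal A_N$. In particular, $\mathcal A_N$ has finite volume.
\end{proposition}

\begin{proof}
Fix the coordinates and the marking. Restrict to $r_l\le R_{U_l}<2r_l$ and $w_l\le v_{U_l}<2w_l$, where $1\le r_l\le w_l$ are powers of two, and put $w_*=\max_lw_l$. For a Jacobi vector $X$ of $U_l$, let $b(X)=2r_l$ if it is a position and $b(X)=2w_l$ if it is a velocity. Thus $|X|\le b(X)$.

First integrate over $\eta_0$ of a subsystem with $w_l=w_*$, using (ii) and \eqref{eq:shell}. Then integrate over the other $\eta_0$, using $|h|\le v$, and over all $\xi_0$. Since $\sigma d\ge d+3$, the result is at most a constant times
\[
w_*^{-\theta/2}\prod_lw_l^{\,d-1-\sigma d}\le w_*^{-\theta/2}\prod_lw_l^{-4}.
\]
By \eqref{eq:cyl}, an unmarked pair $(\xi_1,\eta_1)$ of $U_l$ contributes $O(r_lw_l)$.

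Now consider the marked pairs of one family. After splitting into finitely many cases, we may assume that a specified vector $X_*$ is the longest of their vectors. Let $Y_*$ be its partner in its pair. When all other vectors are fixed, (iv) and \eqref{eq:cyl} confine $Y_*$ to a set of volume $O(b(Y_*)|X_*|^{1-d})$.

Let $X$ be any remaining marked vector of the family. Both $X$ and $X_*$ are within distance $N$ of one line, and $|X|\le|X_*|$. Hence $|X\wedge X_*|\le2N|X_*|$, and $X$ contributes $O(b(X))$ by \eqref{eq:cyl}. Finally,
\[
\int_{|X_*|\le b(X_*)}|X_*|^{1-d}\,dX_*\lesssim b(X_*).
\]
So the marked pairs also contribute $O(r_lw_l)$ each.

The volume of the whole piece is therefore $\lesssim w_*^{-\theta/2}\prod_l(r_l/w_l)^2$. Multiply by $2w_1/r_1$ and sum over the $r_l$. This leaves $O(w_*^{-\theta/2})$. At most $k(j+1)^{k-1}$ tuples $(w_l)$ have $w_*=2^j$, so the sum over the $w_l$ converges.
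\end{proof}

\begin{proposition}[Small integral for five particles]\label{prop:vol5}
Let $d\ge3$. Uniformly in $E\in\R$, $w\in\N$ and $\eps\in(0,1)$,
\[
\int_{\{|h-E|\le N\}}\Gamma_{N,\eps,w}\,d\lambda\lesssim\eps^{3/2}.
\]
\end{proposition}

\begin{proof}
Integrate first over $\eta_0$. By \eqref{eq:shell} this gives $O(|\xi_0|^{-\alpha(d-2)/2})$, and we then drop the energy condition.

Next put $\beta=\xi_2\wedge\eta_2$. Condition \eqref{eq:star} implies $|\xi_3\wedge\beta|\le N|\xi_3|$. So $\xi_3/|\xi_3|$ is within $N/|\beta|$ of the plane of $\beta$, and such unit vectors have measure $O(|\beta|^{2-d})$. With \eqref{eq:cyl} for $\eta_3$, the pair $(\xi_3,\eta_3)$ contributes
\[
O\bigl(\eps\omega^2|\beta|^{2-d}\bigr).
\]
For fixed $\xi_2$ of length $s$, identify $\xi_2\wedge\eta$ with $s\eta^\perp\in\R^{d-1}$, where $\eta^\perp$ is the component orthogonal to $\xi_2$. The integral of $|\beta|^{2-d}$ over any ball of radius $b$ in $\R^{d-1}$ is $O(b)$.

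\emph{The set $S$.} Here $|\beta|\le Nw$, so the integral of $|\beta|^{2-d}$ over $\eta_2$ is $O(w^2s^{1-d})$. Integration over $\xi_2$ turns this into $O(\eps w^3)$. The pair $(\xi_1,\eta_1)$ contributes $O(w^{-d(\sigma-1)})$. Finally,
\[
w^{-1}\int_{|\xi_0|\le Nw^{-\sigma}}|\xi_0|^{-1-\alpha d/2}\,d\xi_0\lesssim w^{-(d-1)(\sigma-1)},
\]
where the integral converges since $\alpha d/2\le d^2/(d+3)<d-1$. The product of all factors is
\[
\lesssim\eps^2w^{5-(2d-1)(\sigma-1)}\le\eps^2,
\]
because $(2d-1)(\sigma-1)\ge6-3/d\ge5$.

\emph{The sets $S_u$.} The variable $\xi_0$ contributes $O(\omega^{d-2-\sigma d})=O(\omega^{-5})$. By \eqref{eq:cyl}, the variable $\xi_1$ contributes $O(u^{-(1+\gamma)(d-1)})=O(u^{-d-1})$, since $\gamma(d-1)=3-3/d\ge2$.

Put $\beta'=\xi_2\wedge(\eta_2+\mu\eta_1)$. Then $|\beta'|\lesssim\omega$ and $|\beta-\beta'|\lesssim su$. Integrating over $\beta'$ and $\beta-\beta'$ in either order gives
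\[
\iint|\beta|^{2-d}\,d\beta\,d\beta'\lesssim\min\{\omega^{d-1}su,\ \omega(su)^{d-1}\}\le\omega^{3/2}(su)^{d-3/2}.
\]
The change from $(\eta_1^\perp,\eta_2^\perp)$ to $(\beta,\beta')$ yields a factor $O(s^{2-2d})$. The components of $\eta_1,\eta_2$ along $\xi_2$ yield $O(u\omega)$. So the integral of $|\beta|^{2-d}$ over $(\xi_2,\eta_1,\eta_2)$ is
\[
\lesssim\omega^{5/2}u^{d-1/2}\int_0^{\eps\omega}s^{-1/2}ds\lesssim\eps^{1/2}\omega^3u^{d-1/2}.
\]
With its weight $u$, the set $S_u$ therefore contributes at most a constant times
\[
u\cdot\omega^{-5}\cdot u^{-d-1}\cdot\eps\omega^2\cdot\eps^{1/2}\omega^3u^{d-1/2}=\eps^{3/2}u^{-1/2}.
\]
This is summable over the powers of two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Fix the partition into subsystems, the choice of the unbounded ones, and their grouping into families. There are finitely many possibilities. For $N\in\N$, let $\chi_N$ be the indicator function on $P$ of the following conditions:
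\begin{itemize}
\item $|q_C|,|\dot q_C|\le N$ for every subsystem $C$;
\item every bounded subsystem with at least two particles lies in its set $\mathcal B_N$;
\item the unbounded four-particle subsystems, if any, lie in $\mathcal A_N$.
\end{itemize}
Every orbit under consideration has $\chi_N=1$ at late times, for all large $N$.

(a) If there is an unbounded subsystem $U_1$, put $g=\chi_N\,v_{U_1}/R_{U_1}$. This function is integrable by Propositions~\ref{prop:coll} and~\ref{prop:vol4}. For large $N$ its time integral along the orbit diverges, since $v/R\ge\dot R/R$ and $R\to\infty$.

If all subsystems are bounded, one of them, say $C$, has at least two particles, since otherwise the solution would extend beyond $T$. Then Proposition~\ref{prop:coll} gives the same two properties for $g=\chi_N\,\rho_C^{-1-\alpha/2}$. In both cases Lemma~\ref{lem:crit} and a union over $N$ prove (a).

(b) Let $U$ be the unbounded five-particle subsystem. Put $E=-\sum_{C\ne U}h_C$, with $h_C=0$ for single particles. By conservation of $H$, the difference $h_U-E$ is bounded along the orbit. Define
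\[
g_w=\chi_N\,\ind_{\{|h_U-E|\le N\}}\,\Gamma_{N,\eps,w}.
\]
Neither $\chi_N$ nor $E$ depends on the internal variables of $U$. Integrating over these variables first, we obtain from Propositions~\ref{prop:vol5}, \ref{prop:coll} and~\ref{prop:vol4} that
\[
\sup_w\int_Pg_w\,d\lambda\lesssim\eps^{3/2}.
\]
By Proposition~\ref{prop:exch}, $L_U$ is bounded. So by Proposition~\ref{prop:visit}, each orbit in (b) has an $N$ such that $T^+\le N$ and
\[
\liminf_{w\to\infty}\int_0^{T^+}g_w\circ\Phi_t\,dt\ge1/N\qquad\text{for every }\eps\in(0,1).
\]
For fixed $N$, Lemma~\ref{lem:crit} shows that these initial conditions have outer measure $O(\eps^{3/2})$ for every $\eps$. They form a null set, and the union over $N$ proves (b).
\end{proof}

\end{document}
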